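\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\Hi{{\mathcal H}}
\def\K{{\mathcal K}}
\def\Lc{{\mathcal L}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\R{{\mathcal R}}
\def\Sc{{\mathcal S}}
\def\g{\gamma}
\def\e{\varepsilon}
\def\1{{\mathbf 1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Construction of interacting locally covariant quantum field theories in two dimensions through twisted tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, without perturbation theory, a family of locally covariant quantum field theories in the sense of Brunetti, Fredenhagen and Verch on all two-dimensional globally hyperbolic spacetimes. They satisfy Einstein causality and the time-slice axiom, and they carry a covariant space of locally quasi-equivalent states. On Minkowski space they are massive and asymptotically complete, with a nontrivial S-matrix.

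The interaction comes from Tanimoto's twisting of a tensor product by inner symmetries. We use intermediate type I factors to show that the twisted local algebras depend only on the local geometry, and to glue them along compact Cauchy surfaces.
\end{abstract}

\section{Introduction}\label{introduction}

The principle of local covariance \cite{BFV03} asks that a quantum field theory be defined on all globally hyperbolic spacetimes at once, in such a way that the observables of a region do not depend on the spacetime around it. Free fields satisfy this principle \cite{Dimock80, BFV03}, and so do interacting fields as formal power series \cite{BF00, HW01, HW02}. A basic problem is to find a model which satisfies it exactly, has physical states, and interacts (see \cite{FV15, HW15} for surveys of the subject). In this paper we solve this problem in two dimensions. Interaction is meant in the sense that the S-matrix on Minkowski space is nontrivial.

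Several non-perturbative constructions come close. The $P(\phi)_2$ models exist on de Sitter space \cite{FHN75, BJM23} and, with variable coefficients, on the plane \cite{Dimock84}. Local algebras of the sine-Gordon model have been obtained from a convergent series \cite{BFR21}. These works concern particular backgrounds. Conformal theories can be placed on all two-dimensional spacetimes \cite{BGS22}, but their scattering is trivial \cite{Tanimoto12}. The dynamical C*-algebras of Buchholz and Fredenhagen \cite{BF20, BDFR23} make sense for arbitrary interactions, but the existence of vacuum states on them is open in general. Deformation methods have produced wedge-local models on spacetimes with suitable Killing fields \cite{DLM11}. To our knowledge, no theory has been shown to combine local covariance on all spacetimes, the time-slice axiom and nontrivial scattering.

Our starting point is an idea of Tanimoto \cite{Tanimoto14}. He takes two copies of a net on two-dimensional Minkowski space with a conserved charge $Q$, and conjugates the wedge algebra of one copy by $e^{2\pi i\kappa Q\otimes Q}$. He observes that this operation takes a type I factor lying between two wedge algebras to a type I factor. Hence the twisted wedge inclusions are split, and local observables exist by \cite{BL04, Lechner08}. Applied to the complex massive free field, this gives an interacting net of Federbush type.

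The twist refers to the total charge and to infinitely extended regions, and this causes two difficulties on a general spacetime. First, a twisted local observable acts on the free fields along a whole half-line, so it is not evident that it is independent of the geometry far away. Second, a compact Cauchy surface has no half-lines at all. We resolve both with intermediate type I factors. They show that a change of the exterior acts by a product of a left and a right neutral unitary, which twisted local observables cannot detect. They also cut a Cauchy surface into cells, which can be reassembled on a circle.

The result is Theorem \ref{th:main}. Besides causality and the time-slice axiom, our theories have local quasi-equivalence, the split property and Reeh-Schlieder states on every spacetime. Their interaction is that of \cite{Tanimoto14}, so the scattering phase does not depend on the momenta.

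Section \ref{preliminaries} collects the geometry and recalls the twisted net. In Section \ref{transporters} we move twisted algebras from one spacelike curve to another. Sections \ref{line} and \ref{circle} define the theory for noncompact and compact Cauchy surfaces, respectively. States and scattering are treated in Section \ref{states}.

\section{Preliminaries}\label{preliminaries}

\subsection{Locally covariant theories}

A {\bf spacetime} is a connected, oriented, time-oriented, globally hyperbolic Lorentzian manifold of dimension two. A {\bf morphism} $\psi:N\to M$ is an isometric embedding which preserves both orientations and has a causally convex open image. It is {\bf Cauchy} if its image contains a Cauchy surface of $M$.

A {\bf locally covariant theory} \cite{BFV03} is a functor $\A$ from this category to unital C*-algebras with injective unital $*$-homomorphisms. We require:
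\begin{enumerate}
\item[(1)] {\bf (Einstein causality)} If $\psi_1:N_1\to M$ and $\psi_2:N_2\to M$ have causally disjoint images, then the ranges of $\A(\psi_1)$ and $\A(\psi_2)$ commute.
\item[(2)] {\bf (Time-slice axiom)} If $\psi$ is Cauchy, then $\A(\psi)$ is an isomorphism.
\end{enumerate}
A {\bf state space} assigns to each $M$ a nonempty convex set of states of $\A(M)$. These sets must be stable under the operations $\omega\mapsto\omega(x^*\,\cdot\,x)/\omega(x^*x)$ and under pull-back by morphisms.

\subsection{Two-dimensional spacetimes}\label{geometry}

On $\RR^2$ with the metric $dt^2-dx^2$ we use the null coordinates $x^\pm=x\pm t$. We write $p\prec q$ if $p^+<q^+$ and $p^-<q^-$, that is, if $q$ lies spacelike to the right of $p$. The notation $p\preceq q$ means $p\prec q$ or $p=q$.

Every spacetime has a smooth spacelike Cauchy curve \cite{BS03}. We say that it is of {\bf line type} if this curve is noncompact, and of {\bf circle type} otherwise.

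Let $M$ be of line type. A {\bf slice} is a smooth spacelike curve $\g$ in $M$, defined on an open interval and directed to the right. A {\bf Cauchy slice} is a slice defined on $\RR$ whose image is a Cauchy curve. A {\bf chart} is a conformal embedding of $M$ into $\RR^2$ which preserves both orientations and has a causally convex open image. In a chart, slices are the curves with $\dot\g^\pm>0$. Part (a) of the next lemma is well known, see \cite{BGS22}.

\begin{lemma}\label{lm:geometry}
Let $\g$ be a Cauchy slice of $M$.
\begin{enumerate}
\item[(a)] There is a chart in which $\g$ is the axis $s\mapsto(0,s)$. With each point $p$, its image contains the closed triangle $\triangle(p)$ bounded by the axis and the two null lines through $p$.
\item[(b)] Let $K\subset M$ be a finite set totally ordered by $\prec$ in this chart, or a compact piece of a slice. Then $K$ lies on a Cauchy curve of $M$ of the form $t=F(x)$, with $F\in C_c^\infty(\RR)$ and $|F'|<1$.
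\end{enumerate}
\end{lemma}
\begin{proof}
(a) The orientations distinguish two null foliations. Each leaf meets $\g$ exactly once, and transversally. Let $x^\pm(p)$ be the parameters at which the two leaves through $p$ meet $\g$. These functions are submersions whose kernels are the two null directions, so $(x^+,x^-)$ is a conformal local diffeomorphism. It is injective, since a level set of $x^+$ is a single leaf, along which $x^-$ is strictly monotone. With each point, the image contains both null segments from that point to the axis. Using this twice, we see that it contains $\triangle(p)$. A union of such triangles is causally convex.

(b) Replace each point by a short horizontal segment, or prolong the given piece slightly. The resulting compact set $K'\subset M$ is the graph of a function with Lipschitz constant less than $1$. For $c\le1$ close to $1$, let $F_c$ be the median of three functions: $0$ and the smallest and the largest $c$-Lipschitz extension to $\RR$. It is a $c$-Lipschitz extension, supported in a fixed compact set. As $c\to1$ it converges uniformly to $F_1$, whose graph lies in the union of the axis and the triangles $\triangle(p)$, $p\in K'$. Hence the graph of $F_c$ lies in $M$ for some $c<1$. Mollifying $F_c$ away from $K$ gives $F$. The graph of $F$ is a Cauchy curve because the region between it and the axis is relatively compact in $M$.
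\end{proof}

A null line meets a causally convex set in a connected set. Therefore every change of chart has the form $(x^+,x^-)\mapsto(h_+(x^+),h_-(x^-))$ with $h_\pm'>0$. It follows that $\prec$ is defined intrinsically on $M$ and is preserved by morphisms. Two distinct points are comparable if and only if no causal curve joins them.

If $M$ is of circle type, its universal cover $\widetilde M$ is of line type. Apply (a) to a lifted Cauchy curve parametrized with period $1$. The deck group is then generated by $\tau(t,x)=(t,x+1)$. The proof of (b) shows that a totally ordered union of finitely many $\tau$-orbits lies on the graph in $\widetilde M$ of a smooth $1$-periodic $F$ with $|F'|<1$.

\subsection{The complex massive free field}\label{free}

Fix $m>0$ and $\xi\in\RR$. We consider the equation $(\Box_g+m^2+\xi R)\phi=0$ for complex $\phi$. In a chart with metric $e^{2w}(dt^2-dx^2)$ it reads
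\begin{equation}\label{eq:kg}
(\partial_t^2-\partial_x^2+v)\phi=0,\qquad v=e^{2w}(m^2+\xi R).
\end{equation}
The {\bf data} of $\phi$ on a slice $\g$ are the pair $f=(f_0,f_1)$ given by
\[
f_0=\phi\circ\g,\qquad
f_1=\dot\g^+\,(\partial_+\phi)\circ\g-\dot\g^-\,(\partial_-\phi)\circ\g,
\]
where $\partial_\pm=\partial/\partial x^\pm$. They do not depend on the chart. For an open interval $I$ let $\Sc(I)=C_c^\infty(I,\CC^2)$. The space $\Sc=\Sc(\RR)$ carries the symplectic form $\sigma(f,f')=\operatorname{Re}\int(\overline{f_0}f_1'-\overline{f_1}f_0')$.

Let $f\in\Sc$ be supported in the domain of $\g$. There is a unique solution $\phi_{\g,f}$ which has data $f$ on $\g$ and is supported in the union of the causal future and past of $\g(\supp f)$. Indeed, a compact piece of $\g$ extends to a Cauchy curve by Lemma \ref{lm:geometry}. Let $T_{\g'\g}f$ denote the data of $\phi_{\g,f}$ on another slice $\g'$. Uniqueness and finite propagation speed give the following properties, for any smooth real $v$.
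\begin{enumerate}
\item[(E1)] $T_{\g'\g}$ is unchanged if $M$ is replaced by a connected, causally convex open subset containing both slices.
\item[(E2)] Let $\g(a)=\g'(a')$ and $\g(b)=\g'(b')$ with $a<b$. For every small $\delta>0$ there is $\e>0$ such that, for $f\in\Sc(a-\e,b+\e)$, the data $f'=T_{\g'\g}f$ lie in $\Sc(a'-\delta,b'+\delta)$ and $\phi_{\g',f'}=\phi_{\g,f}$.
\item[(E3)] If $\g$ and $\g'$ are Cauchy slices, $T_{\g'\g}$ is a symplectic bijection of $\Sc$. It maps $\Sc(a,\infty)$ onto $\Sc(a',\infty)$ whenever $\g(a)=\g'(a')$.
\end{enumerate}
In (E2) it suffices to arrange $\g'(a'-\delta)\prec\g(a-\e)$ and $\g(b+\e)\prec\g'(b'+\delta)$.

Next let $W(f)$, $f\in\Sc$, be the time-zero Weyl operators of the complex free field of mass $m$ on Minkowski space. They act irreducibly on the Fock space $\Hi$, with vacuum $\Omega$ and Poincar\'e representation $U_0$. As a real Hilbert space, the one-particle space $\K$ is the completion of $\Sc$ in the norm
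\[
\|f\|^2=\|\Lambda^{1/2}f_0\|_{L^2}^2+\|\Lambda^{-1/2}f_1\|_{L^2}^2,\qquad
\Lambda=(m^2-d^2/ds^2)^{1/2}.
\]
The group ${\rm O}(2)$ acts on $\Sc$ by phases and complex conjugation. This action is implemented by a representation $\Gamma$ which fixes $\Omega$, and the charge $Q$ generates the rotations. Put $\F(I)=\{W(f):f\in\Sc(I)\}''$. We use three known facts.
\begin{enumerate}
\item[(F1)] $\F(a,\infty)$ is a factor with commutant $\F(-\infty,a)$, and $\F(a,\infty)\cap\F(-\infty,b)=\F(a,b)$ for $a<b$ \cite{Araki}.
\item[(F2)] For $a<b$ there is an ${\rm O}(2)$-invariant type I factor $\R$ with $\F(b,\infty)\subset\R\subset\F(a,\infty)$. The inclusion is split by \cite{BL04}, and the canonical intermediate factor of \cite{DL84} is invariant.
\item[(F3)] Let $T$ be a symplectic bijection of $\Sc$, bounded on $\K$, such that $T^*T-\1$ is Hilbert-Schmidt. Then there is a unitary $U$ with $UW(f)U^*=W(Tf)$ \cite{Shale62}. (The inverse of $T$ is automatically bounded, as $\|f\|=\sup_{f'}|\sigma(f,f')|/\|f'\|$.)
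\end{enumerate}

We call a unitary $U$ on $\Hi$ {\bf symmetric} if $\Gamma(h)U\Gamma(h)^*\in\CC U$ for all $h\in{\rm O}(2)$. The scalars form a character of ${\rm O}(2)$, and every rotation is a commutator. Hence {\em a symmetric unitary commutes with $Q$}.

\subsection{The twisted net}\label{twisted}

Fix $\kappa\in\RR$. On $\Hi\otimes\Hi$ put $\widetilde V=e^{2\pi i\kappa Q\otimes Q}$, $\widetilde U=U_0\otimes U_0$ and $\widetilde\Omega=\Omega\otimes\Omega$. For a von Neumann algebra $\N$ on $\Hi$ which is invariant under $\Ad e^{isQ}$, let
\[
\widetilde\N=(\N\otimes\1)\vee\Ad\widetilde V(\1\otimes\N).
\]
The twisted algebras of half-lines and intervals are
\[
\M(a)=\widetilde{\F(a,\infty)},\qquad \A(a,b)=\M(a)\cap\M(b)'\quad(a<b).
\]
The algebras $\A(a,b)$ increase with the interval, and those of disjoint intervals commute. We quote \cite[Sections 3--5]{Tanimoto14}.

\begin{theorem}[Tanimoto]\label{th:tanimoto}
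The images of the algebras $\A(a,b)$ under $\Ad\widetilde U(g)$ are the double cone algebras of a Haag-Kastler net on Minkowski space, and $\widetilde\Omega$ is cyclic for each of them. This net is massive and asymptotically complete. Its S-matrix factorizes, and two particles from different tensor components scatter with a phase $e^{\pm2\pi i\kappa}$.
\end{theorem}

The next lemma is the key observation of \cite{Tanimoto14}. We include a short proof.

\begin{lemma}\label{lm:type1}
If $\R$ is a type I factor invariant under $\Ad e^{isQ}$, then $\widetilde\R$ is a type I factor. In particular, $\M(b)\subset\M(a)$ is split for $a<b$.
\end{lemma}
\begin{proof}
The action on $\R$ is inner. So $Q=Q_{\rm L}+Q_{\rm R}$, with $Q_{\rm L}$ affiliated to $\R'$ and $Q_{\rm R}$ to $\R$. Put $X=e^{2\pi i\kappa Q_{\rm R}\otimes Q_{\rm R}}$ and $Y=e^{2\pi i\kappa Q_{\rm L}\otimes Q_{\rm R}}$. Then $\Ad\widetilde V=\Ad(YX)$ on $\1\otimes\R$, while $Y$ commutes with $\R\otimes\1$. Therefore
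\[
\widetilde\R=\Ad Y\big((\R\otimes\1)\vee\Ad X(\1\otimes\R)\big).
\]
The algebra in brackets lies in $\R\otimes\R$ and contains $e^{isQ_{\rm R}}\otimes\1$ and $\1\otimes e^{isQ_{\rm R}}$. Thus it contains $X$ and equals $\R\otimes\R$. The last claim follows from (F2).
\end{proof}

We now draw some consequences of the split property, in the spirit of \cite{Mueger98}. Let $\theta$ be the spatial translation by one unit, so that $\theta(\A(a,b))=\A(a+1,b+1)$.

\begin{lemma}\label{lm:cells}
\begin{enumerate}
\item[(a)] For each $n\ge1$ there are commuting type I factors $\B_j\subset\A(I_j)$, $j\in\ZZ$, where $I_j=(\frac{j-1}n,\frac{j+1}n)$, such that $\theta(\B_j)=\B_{j+n}$ and
\[
\A(a,b)\subset\B(a,b):=\bigvee_{j=\lfloor na\rfloor}^{\lceil nb\rceil}\B_j\subset\A\big(a-\tfrac2n,\,b+\tfrac2n\big).
\]
\item[(b)] If two normal homomorphisms of $\A(a-\e,b+\e)$ agree on $\A(I)$ for all sufficiently short subintervals $I$, then they agree on $\A(a,b)$.
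\item[(c)] $\A(a,b)$ is a type III factor. It is generated by the algebras $\A(a',b')$ with $a<a'<b'<b$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose a type I factor $\N_0$ with $\M(\frac1n)\subset\N_0\subset\M(0)$. Let $\N_j$ be its translate by $j/n$ and put $\B_j=\N_{j-1}\cap\N_j'$. Since the $\N_j$ are nested type I factors, $\B_i\vee\dots\vee\B_j=\N_{i-1}\cap\N_j'$. All the inclusions follow from this formula.

(b) For large $n$ the two maps agree on every factor $\B_j$ occurring in $\B(a,b)$.

(c) Fix $a<a_0<b_0<b$ and a type I factor $\N$ between $\M(b_0)$ and $\M(a_0)$. With respect to the decomposition $\N'\otimes\N$ we have $\M(a')=\C_1(a')\otimes\N$ for $a'\le a_0$, and $\M(b')'=\N'\otimes\C_2(b')$ for $b'\ge b_0$. Hence $\A(a',b')=\C_1(a')\otimes\C_2(b')$. Wedge algebras of a massive theory with unique vacuum are type III factors \cite{Driessler75}, so the same holds for $\C_1$, $\C_2$ and their tensor product. By continuity of translations, $\C_1(a')$ increases to $\C_1(a)$ as $a'\downarrow a$, and $\C_2(b')$ increases to $\C_2(b)$ as $b'\uparrow b$.
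\end{proof}

We refer to the factors $\B_j$ as {\bf cells}.

\section{Local dynamics through type I factors}\label{transporters}

We shall attach the algebra $\A(a,b)$ to the piece $\g((a,b))$ of any slice in any spacetime of line type. For this we need canonical isomorphisms between the algebras of two pieces with the same endpoints.

Suppose that $\g(a)=\g'(a')$ and $\g(b)=\g'(b')$ with $a<b$. A {\bf transporter} from $\g$ to $\g'$ over $(a,b)$ is a symmetric unitary $U$ on $\Hi$ with two properties:
\begin{enumerate}
\item[(T1)] For some $\e>0$, $UW(f)U^*=W(T_{\g'\g}f)$ for all $f\in\Sc(a-\e,b+\e)$.
\item[(T2)] $\Ad U$ maps $\F(a,\infty)$ onto $\F(a',\infty)$ and $\F(b,\infty)$ onto $\F(b',\infty)$.
\end{enumerate}
Transporters are far from unique. We show that they exist and that their action on $\A(a,b)$ is unique.

\subsection{Existence of transporters}

A slice $\g:\RR\to\RR^2$ is {\bf straight at infinity} if $\g(s)=\g_0(s):=(0,s)$ for large $|s|$. The following is a variant, with a potential, of the result of Torre and Varadarajan on the massless field \cite{TV98}.

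\begin{lemma}\label{lm:shale}
Let $v$ be any smooth real function on $\RR^2$, and let $\g,\g'$ be straight at infinity. Then the evolution $T_{\g'\g}$ for \eqref{eq:kg} is implemented by a symmetric unitary.
\end{lemma}
\begin{proof}
It is enough to treat $T=T_{\g\g_0}$. Since $v$ is real, $T$ commutes with ${\rm O}(2)$. So any implementer is symmetric, and we may check (F3) on real data. Put $j_\pm=\frac12(\partial_sf_0\pm f_1)$ and give $H^{-1/2}$ the norm $\|j\|_{-1/2}=\|\Lambda^{-1/2}j\|_{L^2}$. Then
\begin{equation}\label{eq:norm}
\|f\|^2=2\|j_+\|_{-1/2}^2+2\|j_-\|_{-1/2}^2+m^2\|f_0\|_{-1/2}^2 .
\end{equation}
The maps $h_\pm=\g^\pm$ are diffeomorphisms of $\RR$, equal to the identity outside some interval $[-r,r]$. Let $\phi=\phi_{\g_0,f}$, and mark the quantities belonging to $Tf$ with a hat. In null coordinates \eqref{eq:kg} is $\partial_+\partial_-\phi=\frac14v\phi$. Integrating it along null lines, we get
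\[
\hat j_\pm=D_\pm j_\pm+k_\pm,\qquad \hat f_0=f_0+k_0,
\]
where $D_\pm j=h_\pm'\cdot(j\circ h_\pm)$, $k_0=\phi\circ\g-f_0$,
\[
k_+(s)=\frac14h_+'(s)\int_{h_+(s)}^{h_-(s)}(v\phi)(h_+(s),y)\,dy,
\]
and $k_-$ is obtained by exchanging the two null coordinates. All three functions $k$ are supported in $[-r,r]$. By \eqref{eq:norm} it suffices to prove that $D_\pm^*D_\pm-\1$ is Hilbert-Schmidt on $H^{-1/2}$, and that $f\mapsto k_\pm,k_0$ are Hilbert-Schmidt from $\K$ to $H^{-1/2}$.

The kernel of $\Lambda^{-1}$ is $G(x-y)$ with $G(x)=\pi^{-1}K_0(m|x|)$. With $g=h_\pm^{-1}$, the form $\|D_\pm j\|_{-1/2}^2-\|j\|_{-1/2}^2$ has the kernel
\[
G(g(x)-g(y))-G(x-y).
\]
This kernel is $C^1$, because $G(x)+\pi^{-1}\log|x|$ is $C^1$ and $\log\frac{g(x)-g(y)}{x-y}$ is smooth. It vanishes when $x$ and $y$ both lie outside $[-r,r]$. It decays exponentially in $|x-y|$, and so does its gradient. Hence it lies in $H^1(\RR^2)\subset H^{1/2}\otimes H^{1/2}$, which is the first claim.

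For the second claim, let $P$ be the primitive of $f_1$ whose integral against a fixed positive test function vanishes. Put $u_\pm=\frac12(f_0\pm P)$. For each $\chi\in C_c^\infty(\RR)$ the maps $f\mapsto\chi u_\pm$ are bounded from $\K$ to $H^{1/2}$. By d'Alembert's formula,
\[
\phi=u_+(x^+)+u_-(x^-)+\varrho,\qquad \varrho(p)=-\frac12\int_{\triangle(p)}v\phi\,dt\,dx .
\]
Gronwall's inequality bounds $|\varrho|$ on the square $|x^\pm|\le r$ by a constant times the $L^1(-r,r)$-norms of $u_\pm$, hence by $C\|f\|$.

Insert this decomposition into $k_\pm$ and $k_0$. Two kinds of terms appear, all supported in $[-r,r]$.
\begin{itemize}
\item Terms $c\cdot(u_\pm\circ h_\pm)$ with a fixed $c\in C_c^\infty(\RR)$, and $u_\pm\circ h_\pm-u_\pm$. They are bounded in $H^{1/2}$ by $C\|f\|$. They give Hilbert-Schmidt maps into $H^{-1/2}$, because $\Lambda^{-1/2}\chi\Lambda^{-1/2}$ is Hilbert-Schmidt on $L^2(\RR)$ for $\chi\in C_c^\infty(\RR)$.
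\item Terms containing $\varrho$, or an integral of $u_\pm$ over its own variable. They are bounded pointwise by $C\|f\|$. For such a map $Z$ and an orthonormal basis $(e_i)$ of $\K$ we have $\sum_i|(Ze_i)(s)|^2\le C^2$. So $Z$ is Hilbert-Schmidt even into $L^2$.
\end{itemize}
This proves the second claim.
\end{proof}

\begin{lemma}\label{lm:existence}
Let $\g,\g'$ be slices of a spacetime $M$ of line type, with $\g(a_i)=\g'(a_i')$ for $a_0<\dots<a_k$. There is one unitary which is a transporter over $(a_i,a_j)$ for all $i<j$.
\end{lemma}
\begin{proof}
We work in a chart. Take compact intervals $A,A'$ in the domains of $\g,\g'$ which contain $[a_0,a_k]$ and $[a_0',a_k']$ in their interiors. The increasing functions $\g^\pm|_A$ extend to diffeomorphisms of $\RR$ equal to the identity near infinity. So $\g|_A$ extends to a slice $\hat\g$ of $\RR^2$ which is straight at infinity. Extend $\g'|_{A'}$ to $\hat\g'$ likewise.

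By global hyperbolicity, $\g(A)\cup\g'(A')$ has a connected, causally convex, relatively compact open neighborhood $O$ in $M$. Choose a smooth real $\hat v$ on $\RR^2$ which equals $v$ on $O$. Let $U$ be the unitary of Lemma \ref{lm:shale} for $\hat v,\hat\g,\hat\g'$. It satisfies (T2) at every $a_i$ by (E3). If $f$ is supported close enough to $[a_0,a_k]$, then $T_{\g'\g}f$ and $T_{\hat\g'\hat\g}f$ are supported in the interior of $A'$ by (E2), and they agree there by (E1). This gives (T1).
\end{proof}

\subsection{Independence of the exterior}

In general $\A(a,b)$ is not contained in $\F(a-\e,b+\e)\otimes\F(a-\e,b+\e)$, so (T1) does not by itself fix the action of $U\otimes U$ on it. The following lemma is what makes the twisted theory local in the geometry.

\begin{lemma}\label{lm:rigidity}
Let $U$ be a symmetric unitary which commutes with $\F(a-\e,b+\e)$. Assume that $\Ad U$ maps each of $\F(a,\infty)$ and $\F(b,\infty)$ onto itself. Then $U\otimes U$ commutes with $\A(a,b)$.
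\end{lemma}
\begin{proof}
By (F1) and (F2) there are ${\rm O}(2)$-invariant type I factors $\Lc,\R$ with
\[
\F(-\infty,a-\e)\subset\Lc\subset\F(-\infty,a),\qquad
\F(b+\e,\infty)\subset\R\subset\F(b,\infty).
\]
Put $\C=\R'\cap\F(b,\infty)$. Then $\F(b,\infty)\cong\C\otimes\R$ and $\C$ is a factor, so $\R=\C'\cap\F(b,\infty)$. By (F1), $\C\subset\F(b,b+\e)$, and thus $\Ad U$ fixes $\C$ pointwise. It follows that $\Ad U(\R)=\R$. In the same way $\Ad U(\Lc)=\Lc$.

Moreover $(\Lc\vee\R)'\subset\F(a-\e,b+\e)$, so $U\in\Lc\vee\R\cong\Lc\otimes\R$. Automorphisms of type I factors are inner. Therefore $U=U_{\rm L}U_{\rm R}$ with unitaries $U_{\rm L}\in\Lc$ and $U_{\rm R}\in\R$, which are unique up to phases. By this uniqueness, both are symmetric. In particular, {\em each of them commutes with $Q$}.

Consequently $U_{\rm R}\otimes U_{\rm R}=(U_{\rm R}\otimes\1)\Ad\widetilde V(\1\otimes U_{\rm R})$ belongs to $\M(b)$. The operator $U_{\rm L}\otimes U_{\rm L}$ commutes with $\widetilde V$ and with $\F(a,\infty)\otimes\F(a,\infty)$, so it belongs to $\M(a)'$. Both commute with $\M(a)\cap\M(b)'$.
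\end{proof}

\begin{proposition}\label{pr:alpha}
Let $U$ be a transporter from $\g$ to $\g'$ over $(a,b)$. Then $\Ad(U\otimes U)$ restricts to an isomorphism
\[
\alpha_{\g'\g}:\A(a,b)\to\A(a',b')
\]
which does not depend on $U$. It has the following properties.
\begin{enumerate}
\item[(a)] $\alpha_{\g''\g'}\alpha_{\g'\g}=\alpha_{\g''\g}$ for three slices through the same two points. If $\g$ and $\g'$ agree near $[a,b]$, then $\alpha_{\g'\g}$ is the identity.
\item[(b)] If $(c,d)\subset(a,b)$ and $\g'$ also passes through $\g(c)$ and $\g(d)$, then the isomorphism over $(c,d)$ is the restriction of that over $(a,b)$.
\item[(c)] $\alpha_{\psi\circ\g',\psi\circ\g}=\alpha_{\g'\g}$ for every morphism $\psi$ between spacetimes of line type.
\end{enumerate}
\end{proposition}
\begin{proof}
As $U$ commutes with $Q$, the unitary $U\otimes U$ commutes with $\widetilde V$. By (T2) it carries $\M(a)$ and $\M(b)$ onto $\M(a')$ and $\M(b')$. If $U_1$ and $U_2$ are two transporters, Lemma \ref{lm:rigidity} applies to $U_2^*U_1$, and this proves independence. By (E2) a product of transporters is a transporter, and $\1$ is one if the slices agree near $[a,b]$. This gives (a). Lemma \ref{lm:existence} gives (b), and (E1) gives (c).
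\end{proof}

\section{The theory on spacetimes of line type}\label{line}

Let $M$ be of line type. By a {\bf pair} we mean two points $p\prec q$. We order pairs by setting $(p,q)\le(p',q')$ if $p'\preceq p$ and $q\preceq q'$. By Lemma \ref{lm:geometry}(a), every pair is below all sufficiently large pairs on a given Cauchy slice. In particular, the set of pairs is directed.

Each slice $\g$ with $\g(a)=p$ and $\g(b)=q$ provides a copy of $\A(a,b)$. Such slices exist by Lemma \ref{lm:geometry}(b). We identify all these copies by the isomorphisms $\alpha_{\g'\g}$, which is consistent by Proposition \ref{pr:alpha}(a). The resulting von Neumann algebra is denoted by $\A_M(p,q)$.

If $(p,q)\le(p',q')$, a slice through all these points gives a normal embedding $\A_M(p,q)\subset\A_M(p',q')$. It is independent of the slice by Proposition \ref{pr:alpha}(b). The embeddings compose correctly, since three nested pairs also lie on one slice. We define the C*-algebra
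\[
\A(M)=\varinjlim\A_M(p,q).
\]
Every slice $\g$ yields compatible embeddings $\iota_\g:\A(a,b)\to\A(M)$, for $[a,b]$ in its domain. They satisfy $\iota_{\g'}\circ\alpha_{\g'\g}=\iota_\g$. For a Cauchy slice, the union of their ranges is dense.

\begin{theorem}\label{th:line}
The formula $\A(\psi)\circ\iota_\g=\iota_{\psi\circ\g}$ makes $\A$ a locally covariant theory on spacetimes of line type. It satisfies Einstein causality and the time-slice axiom.
\end{theorem}
\begin{proof}
Let $\psi:N\to M$. By Proposition \ref{pr:alpha}(c), the formula defines isomorphisms $\A_N(p,q)\to\A_M(\psi p,\psi q)$ compatible with the inclusions. They extend to an isometric homomorphism $\A(\psi)$, and functoriality is clear from the formula. A Cauchy morphism takes Cauchy slices to Cauchy slices, so in this case $\A(\psi)$ is onto.

If two connected regions are causally disjoint, one lies entirely to the left of the other. Pairs taken from the two regions thus form a chain $p_1\prec q_1\prec p_2\prec q_2$. On a slice through this chain they correspond to disjoint intervals, whose algebras commute.
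\end{proof}

\section{The theory on spacetimes of circle type}\label{circle}

The twisted algebras of half-lines have no counterpart on a circle. We define the algebra of such a spacetime by a universal property, as is done for chiral nets in \cite{FRS92}. We have to show that it is nonzero and that it is determined by a single Cauchy curve. The first step is a continuum version of the wrapping of quantum cellular automata \cite{SW04}.

\subsection{Wrapping the time-zero net}

Let $0<\ell\le1$ and let $\N$ be a von Neumann algebra. A {\bf periodic family of range $\ell$} in $\N$ consists of unital normal homomorphisms $\pi_I:\A(I)\to\N$, one for each open interval of length $|I|<\ell$, such that
\[
\pi_{I'}|_{\A(I)}=\pi_I\quad(I\subset I'),\qquad \pi_{I+1}\circ\theta=\pi_I .
\]
By Lemma \ref{lm:cells}(b), two periodic families which agree on short intervals agree wherever both are defined.

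\begin{lemma}\label{lm:wrapping}
There are a type I factor $\B$ with separable predual and a periodic family $\rho$ of range $1$ in $\B$ with the following property. For every periodic family $\pi$ of range at least $\frac34$ in $\N$, there is a unique normal homomorphism $\Phi:\B\to\N$ with $\pi_I=\Phi\circ\rho_I$. In particular, a family of range $\frac34$ extends uniquely to range $1$.
\end{lemma}
\begin{proof}
Take the cells of Lemma \ref{lm:cells} for some $n\ge20$, and put $\B^{(n)}=\B_1\vee\dots\vee\B_n$. If $|I|<1-\frac3n$, then $\B(I)$ is a tensor product of at most $n$ consecutive cells. The maps $\theta^{-k}:\B_{j+kn}\to\B_j$, $1\le j\le n$, send these cells to distinct factors of $\B^{(n)}$. They therefore combine to a normal embedding $\B(I)\to\B^{(n)}$. The restrictions to $\A(I)$ form a periodic family $\rho^{(n)}$ of range $1-\frac3n$.

Let $\pi$ have range at least $\frac34$. After an integer translation of one of them, any two of $I_1,\dots,I_n$ lie in an interval of length at most $\frac12+\frac2n<\frac34$. Hence the algebras $\pi_{I_j}(\B_j)$, $1\le j\le n$, commute. Commuting normal representations of finitely many type I factors extend normally to their tensor product. So there is a unique normal $\Phi:\B^{(n)}\to\N$ which equals $\pi_{I_j}$ on $\B_j$.

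Let $|I|<\frac12$, and let $I'$ be $I$ enlarged by $\frac2n$ on both sides. Then $|I'|<\frac34$. By periodicity, $\pi_{I'}$ agrees on each cell of $\B(I)$ with the composition of $\B(I)\to\B^{(n)}$ and $\Phi$. Thus $\pi_I=\Phi\circ\rho^{(n)}_I$ for short $I$, and therefore whenever both sides are defined.

We have shown that each $\B^{(n)}$ is universal for families of range $\frac34$. So these factors are canonically identified with one factor $\B$. Under this identification the families $\rho^{(n)}$ agree on short intervals, hence they extend one another. Their union is $\rho$.
\end{proof}

\subsection{Moving the Cauchy curve}

Let $M$ be of circle type, with $\widetilde M\subset\RR^2$ and $\tau$ as in Section \ref{geometry}. A pair in $\widetilde M$ is {\bf short} if $p\prec q\prec\tau p$. A {\bf local representation} of $M$ in $\N$ is a family of unital normal homomorphisms
\[
\pi_{p,q}:\A_{\widetilde M}(p,q)\to\N,
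\]
indexed by the short pairs, which is compatible with inclusions and satisfies $\pi_{\tau p,\tau q}\circ\A(\tau)=\pi_{p,q}$.

Let $\G$ be the set of smooth $1$-periodic functions $F$ with $|F'|<1$ whose graph lies in $\widetilde M$. We give it the supremum norm. It is convex, since vertical lines meet $\widetilde M$ in intervals. Put $\g_F(s)=(F(s),s)$ and $\A_F(I)=\iota_{\g_F}(\A(I))$. We have $\tau\g_F(s)=\g_F(s+1)$, and the unit spatial translation on $\Hi$ is a transporter from $\tau\circ\g_F$ to $\g_F$. Hence
\[
\A(\tau)\circ\iota_{\g_F}=\iota_{\g_F}\circ\theta .
\]
So the restriction of a local representation to the short pairs on $\g_F$ is a periodic family of range $1$, once we identify $\A_F(I)$ with $\A(I)$. We call such a family a {\bf family on $F$}.

\begin{proposition}\label{pr:moving}
For every $F_0\in\G$, restriction is a bijection from the local representations of $M$ in $\N$ to the families on $F_0$ in $\N$.
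\end{proposition}
\begin{proof}
We say that $F,G\in\G$ are $\e$-close if
\[
\g_F(s-\e)\prec\g_G(s)\prec\g_F(s+\e)\quad\text{for all }s.
\]
For each $\e>0$ this relation is symmetric, open, and contains the diagonal. It implies $\A_G(I)\subset\A_F(I^\e)$, where $I^\e$ is $I$ enlarged by $\e$ on both sides. Put $\eta=\frac1{10}$.

Let $F,G$ be $\eta$-close and let $\pi$ be a family on $F$. The restrictions of $\pi_{I^\eta}$ to $\A_G(I)$, for $|I|<\frac34$, form a periodic family of range $\frac34$. By Lemma \ref{lm:wrapping} it extends uniquely to a family $\Theta_{GF}\pi$ on $G$. Clearly $\Theta_{FF}$ is the identity. If $F,G,H$ are pairwise $\eta$-close, then
\begin{equation}\label{eq:cocycle}
\Theta_{HG}\Theta_{GF}=\Theta_{HF},
\end{equation}
because for $|I|<\frac12$ both sides give the restriction of $\pi_{I^{2\eta}}$ to $\A_H(I)$.

For arbitrary $F,G$, divide the segment between them into small steps and compose the maps $\Theta$. By \eqref{eq:cocycle} the result is the same for all sufficiently fine divisions. Dividing a triangle in the convex set $\G$ into small triangles shows that \eqref{eq:cocycle} then holds for all triples. Consequently a family on $F_0$ belongs to exactly one system $(\pi^F)_{F\in\G}$ such that $\pi^G=\Theta_{GF}\pi^F$ for all $G$ near $F$. The restrictions of a local representation form such a system, and every short pair lies on some $\g_F$. This proves injectivity.

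For surjectivity, take such a system and a short pair $(p,q)$ with $x$-coordinates $a,b$. We want to put $\pi_{p,q}=\pi^F_{(a,b)}$, where $\g_F$ passes through $p$ and $q$. These $F$ form a convex set, so it is enough to show that this map is locally constant in $F$. Choose $\e\le\eta$ with $b-a+4\e<1$. Let $G$ be near $F$, in particular $\e$-close to it. Then
\[
\A_G(a-\e,b+\e)\subset\A_F(a-2\e,b+2\e).
\]
For a short interval $I\subset(a-\e,b+\e)$, the map $\pi^G_I$ is the restriction of $\pi^F_{I^\eta}$. It is therefore the restriction of $\pi^F_{I^\e}$, and so of $\pi^F_{(a-2\e,b+2\e)}$. By Lemma \ref{lm:cells}(b), $\pi^G_{(a,b)}$ is also a restriction of $\pi^F_{(a-2\e,b+2\e)}$. If both curves pass through $p$ and $q$, this says $\pi^G_{(a,b)}=\pi^F_{(a,b)}$.

Thus $\pi_{p,q}$ is well defined. Two nested short pairs lie on a common $\g_F$, which gives compatibility with inclusions. Periodicity is inherited from the families $\pi^F$.
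\end{proof}

By Lemma \ref{lm:wrapping} and Proposition \ref{pr:moving}, $M$ has a local representation $\pi^M$ in a type I factor, through which every local representation factors by a unique normal homomorphism. This determines the factor up to a unique isomorphism. We define $\A(M)$ to be this factor.

\subsection{Morphisms}

\begin{theorem}\label{th:functor}
The assignment $\A$ extends to a locally covariant theory on all spacetimes. It satisfies Einstein causality and the time-slice axiom.
\end{theorem}
\begin{proof}
Let $\psi:N\to M$. If $M$ is of line type, it contains no closed spacelike curve, since $x^+$ is strictly monotone along such a curve. So $N$ is of line type and Theorem \ref{th:line} applies. Assume now that $M$ is of circle type.

Let $N$ be of line type. Then $\psi$ lifts to an embedding $\tilde\psi:N\to\widetilde M$. The sets $\tau^k\tilde\psi(N)$ are the components of the preimage of $\psi(N)$. A causal curve between two points of this preimage stays in it, because $\psi(N)$ is causally convex. Hence the components are causally convex and mutually causally disjoint. In particular $\tilde\psi$ is a morphism, and every pair in its image is short. We define $\A(\psi)$ on $\A_N(p,q)$ as
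\begin{equation}\label{eq:morphism}
\pi^M_{\tilde\psi p,\tilde\psi q}\circ\A(\tilde\psi).
\end{equation}
By periodicity this does not depend on the lift. It is injective, being a unital normal homomorphism of a factor. So it extends isometrically to $\A(N)$.

Let $N$ be of circle type. The image of a smooth spacelike Cauchy curve of $N$ lifts to the graph of a $k$-periodic function $F$ with $|F'|<1$, where $k\ge1$ is the winding number. The function $F(x+1)-F(x)$ has mean zero and thus vanishes somewhere. As the curve is embedded, this forces $k=1$. Hence $\psi$ lifts to a morphism $\tilde\psi:\widetilde N\to\widetilde M$ which intertwines the deck transformations. Now \eqref{eq:morphism} is a local representation of $N$, and it defines a normal homomorphism $\A(\psi):\A(N)\to\A(M)$. By Proposition \ref{pr:moving}, the local representations of $M$ and those of $N$ both correspond bijectively to their restrictions to this one curve. So pull-back by $\psi$ is a bijection between them, and $\A(\psi)$ is an isomorphism by the universal property.

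Functoriality follows by composing lifts. A Cauchy morphism joins spacetimes of the same type, so the time-slice axiom has been proved.

Finally, two causally disjoint regions in a spacetime of circle type are both of line type. They have lifts $O_1,O_2$ with $O_1\prec O_2\prec\tau O_1$. Pairs $(p_1,q_1)$ in $O_1$ and $(p_2,q_2)$ in $O_2$ are then both below the short pair $(p_1,q_2)$. Their algebras commute in $\A_{\widetilde M}(p_1,q_2)$, and hence in $\A(M)$.
\end{proof}

\section{States and scattering theory}\label{states}

\subsubsection*{The state space}

We call a state of $\A(M)$ {\bf admissible} if it is normal on each $\A_M(p,q)$ when $M$ is of line type, and if it is normal on $\A(M)$ when $M$ is of circle type. In the latter case pairs are understood to be short, and $\A_M(p,q)$ denotes the range of $\pi^M_{p,q}$.

\begin{proposition}\label{pr:states}
The admissible states form a state space. On every spacetime $M$ the following hold.
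\begin{enumerate}
\item[(a)] The GNS representations of admissible states are mutually quasi-equivalent on the algebra of each relatively compact region.
\item[(b)] Each $\A_M(p,q)$ is a type III factor. The inclusion $\A_M(p,q)\subset\A_M(p',q')$ is split if $p'\prec p$ and $q\prec q'$.
\item[(c)] There is an admissible state whose GNS vector is cyclic for the algebra of every nonempty, connected, causally convex open region.
\end{enumerate}
\end{proposition}
\begin{proof}
For $M$ of line type, a Cauchy slice $\g$ gives a representation $\iota_\g^{-1}$ on $\Hi\otimes\Hi$. For $M$ of circle type, take the irreducible normal representation of $\A(M)$. In both cases the Hilbert space is separable and all vector states are admissible. The stability properties follow from the normality of the maps defining $\A(\psi)$, and from the fact that norm limits of normal functionals are normal.

(a) The GNS representation of an admissible state is normal on each $\A_M(p,q)$, and on $\A(M)$ for circle type. The algebra of a relatively compact region lies in one of these factors, and all normal representations of a factor are quasi-equivalent.

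(b) Put the points on one slice and use Lemma \ref{lm:cells}(a) and (c).

(c) We use the representation chosen at the beginning of the proof. A type III factor on a separable Hilbert space has a cyclic vector, and its cyclic vectors form a dense $G_\delta$ set \cite{DM71}. By Baire's theorem some unit vector is cyclic for all $\A_M(p,q)$ where $p$ and $q$ have rational coordinates. Every region contains such a pair.
\end{proof}

\subsubsection*{Minkowski space}

The Poincar\'e group acts on $\A(\RR^2)$ by functoriality. This action was built from compactly supported deformations of slices. To identify the scattering theory, we must compare it with the global representation $\widetilde U$.

\begin{proposition}\label{pr:minkowski}
Let $\pi_0=\iota_{\g_0}^{-1}$. For every proper orthochronous Poincar\'e transformation $g$,
\[
\pi_0\circ\A(g)=\Ad\widetilde U(g)\circ\pi_0 .
\]
The von Neumann algebras which double cones generate in $\pi_0$ are those of Theorem \ref{th:tanimoto}.
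\end{proposition}
\begin{proof}
Let $x\in\A(a,b)$. Choose a slice $\g$ which is straight at infinity and agrees with $g\circ\g_0$ near $[a,b]$. Let $U$ implement $T_{\g_0\g}$, by Lemma \ref{lm:shale} with $v=m^2$. It is a transporter from $\g$ to $\g_0$ over $(-r,r)$ for all large $r$. Therefore
\[
\A(g)(\iota_{\g_0}(x))=\iota_{g\circ\g_0}(x)=\iota_\g(x)=\iota_{\g_0}\big(\Ad(U\otimes U)(x)\big).
\]
On the other hand, $U_0(g)$ is symmetric and implements $T_{\g_0,g\circ\g_0}$. So $U_0(g)^*U$ implements $T_{g\circ\g_0,\g}$. This map fixes the data supported near $[a,b]$. By (E3) it maps $\Sc(a,\infty)$ and $\Sc(b,\infty)$ onto themselves. Lemma \ref{lm:rigidity} now gives $\Ad(U\otimes U)(x)=\Ad\widetilde U(g)(x)$, which is the first claim.

The double cone with base $(a,b)$ on the axis generates $\bigvee_{a<a'<b'<b}\A(a',b')$. This equals $\A(a,b)$ by Lemma \ref{lm:cells}(c). Every other double cone is a Poincar\'e image of one of these.
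\end{proof}

Theorems \ref{th:tanimoto} and \ref{th:functor} and the last two propositions give our main result.

\begin{theorem}\label{th:main}
Let $m>0$, $\xi\in\RR$ and $\kappa\in\RR\setminus\ZZ$. The functor $\A$ is a locally covariant theory on all two-dimensional spacetimes, with Einstein causality and the time-slice axiom. It has a state space with local quasi-equivalence, the split property and Reeh-Schlieder states on every spacetime, as in Proposition \ref{pr:states}.

On Minkowski space this state space contains a Poincar\'e invariant vacuum state. The associated Haag-Kastler net is massive, asymptotically complete and interacting, with the two-particle scattering phases $e^{\pm2\pi i\kappa}$.
\end{theorem}

\section{Summary and outlook}\label{outlook}

We have extended an interacting Haag-Kastler net to all two-dimensional globally hyperbolic spacetimes. The free field equation entered only through the existence of transporters. The rest of the construction used duality, the ${\rm O}(2)$ symmetry and intermediate type I factors. For compact Cauchy curves no further choice was needed, since the local algebras have only one irreducible local representation.

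The interaction is of a simple kind. The commutant of $\M(a)$ is generated by $\Ad\widetilde V(\F(-\infty,a)\otimes\1)$ and $\1\otimes\F(-\infty,a)$ \cite[Section 4.1]{Tanimoto14}. An operator which commutes with both charges commutes with $\widetilde V$. Hence the neutral part of $\A(a,b)$ does not depend on $\kappa$, and on spacetimes of line type the coupling is visible only through charged observables. A locally covariant version of the models with rapidity-dependent scattering \cite{Lechner08} would need a replacement for Lemma \ref{lm:shale}.

We have not constructed pointlike charged fields, nor distinguished states on spacetimes of circle type. In particular, it would be interesting to obtain a de Sitter invariant state and to prove its thermal property. Higher dimensions require a different idea, since there wedge inclusions are not split and the evolution between arbitrary Cauchy surfaces is in general not unitarily implementable \cite{TV99}.

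\end{document}
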